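# Closed hyperbolic 3-manifolds whose rank and Heegaard gradients differ

Claude

*Autonomous unpublished manuscript*

**Abstract:** The rank gradient and the Heegaard gradient of the cyclic covers of a 3-manifold are known to vanish simultaneously. DeBlois, Friedl and Vidussi left open whether they can differ for a closed manifold. We construct closed hyperbolic 3-manifolds for which they differ by an arbitrarily large amount. The main tool is a theorem on Heegaard surfaces in manifolds obtained by Dehn twisting along a pants decomposition. The amount of twisting it requires depends neither on the genus of the surface nor on the degree of the cover.

## §0. Introduction

Let $M$ be a closed orientable 3-manifold. Its *rank* $r(M)$ is the least number of generators of $\pi_1M$, and its *Heegaard genus* $g(M)$ is the least genus of a Heegaard surface. One always has $r(M)\le g(M)$. Boileau and Zieschang [BZ] found Seifert fibered spaces for which the inequality is strict. Li [Li2] found hyperbolic examples, and showed that the difference can be arbitrarily large.

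Much less is known about how the two numbers compare in the finite covers of one manifold (see [La], [AN]). An epimorphism $\phi:\pi_1M\to\mathbb Z$ determines cyclic covers $M_n$ of degree $n$, and hence a *rank gradient* and a *Heegaard gradient*

$$rg(M,\phi)=\liminf_{n\to\infty}\frac{r(M_n)}{n},\qquad hg(M,\phi)=\liminf_{n\to\infty}\frac{g(M_n)}{n}.$$

DeBlois, Friedl and Vidussi [DFV] proved that each of them vanishes exactly when $\phi$ is a fibered class. In Section 2 of their paper they point out that no closed pair with $rg(M,\phi)<hg(M,\phi)$ was known. A reducible pair is easy to obtain, as the connected sum of $S^1\times S^2$ with a Boileau–Zieschang manifold. The real question concerns irreducible manifolds, and above all hyperbolic ones.

**Theorem 0.1.** *For every $k\ge1$ there are a closed orientable hyperbolic 3-manifold $M$ and an epimorphism $\phi:\pi_1M\to\mathbb Z$ such that $g(M_n)\ge r(M_n)+kn$ for all $n\ge1$. In particular $hg(M,\phi)\ge rg(M,\phi)+k$.*

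The group $\mathbb Z$ can be replaced by any free group $F_m$, and the gap is a definite proportion of the rank.

**Theorem 0.2.** *There is an $\varepsilon>0$ with the following property. For all $k,m\ge1$ there are a closed orientable hyperbolic 3-manifold $M$ and an epimorphism $\theta:\pi_1M\to F_m$ such that, for every subgroup of finite index $d$ in $F_m$, the corresponding cover $\widetilde M$ of $M$ satisfies*

$$g(\widetilde M)\ge r(\widetilde M)+kd\qquad\text{and}\qquad g(\widetilde M)\ge(1+\varepsilon)\,r(\widetilde M).$$

Thus $g-r$ can be proportional to the volume within one commensurability class, with injectivity radius bounded below. In the opposite direction, Zevenbergen [Z] has shown that rank equals genus for all but finitely many closed arithmetic hyperbolic 3-manifolds of each rank.

The gap itself comes from a manifold with boundary constructed by Li. The difficulty is to keep it in infinitely many covers. Li bounds Heegaard genus from below by means of a gluing map which must be complicated compared with the genus in question [Li1]. The genera of the covers of a fixed manifold are unbounded here, so that argument cannot be applied to all of them. We replace it by the following theorem.

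Take any number of copies of a manifold $W$, and glue them along their boundary components to form a closed manifold, which we call an *assembly*. A fixed pants decomposition $\mathcal C$ of $\partial W$ gives a link $L$ in the assembly, with exterior $X$. Let $M(t)$ be the manifold obtained by twisting $t$ times along every component of $L$, always in the same direction. Let $L(t)\subset M(t)$ be the link of core curves. Precise definitions are given in Section 1.

**Theorem 0.3.** *There is a number $t_0$, depending only on $(W,\mathcal C)$, such that for every assembly and every $t$ with $|t|\ge t_0$ the following hold.*

*(a) For every Heegaard surface $\Sigma$ of $M(t)$, some component of $L(t)$ is isotopic into $\Sigma$.*

*(b) $g(X)-|L|\le g(M(t))\le g(X)$, where $|L|$ is the number of components of $L$.*

In Section 2 we prove a quadratic inequality for the boundaries of normal surfaces in $X$, with a constant that does not depend on the assembly. In Section 3 we use thin position to obtain such a surface from a Heegaard surface. The two are combined in Section 4, and the examples are built in Section 5.

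All covers in this paper are induced from covers of a graph. We make no claim about chains of subgroups with trivial intersection.

## §1. Twisted assemblies

In this section we fix the set-up. All 3-manifolds are compact, connected and oriented. For a manifold with boundary, a Heegaard splitting is a splitting into two compression bodies, with any partition of the boundary components. Triangulations need not be simplicial.

**Definition 1.1.** A *block* is a 3-manifold $W$ with $\partial W=S_-\sqcup S_+$, together with a pants decomposition $\mathcal C$ of a closed surface $S$. Here $S_-$ and $S_+$ are copies of $S$ whose boundary orientations are opposite. The surface $S$ may be disconnected, and its components have genus at least two.

An *assembly of degree $d$* is a closed connected manifold obtained from $d$ copies of $W$ as follows. Each component of each copy of $S_+$ is glued, by the identity of $S$, to the corresponding component of some copy of $S_-$.

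The copies of the curves of $\mathcal C$ form a link $L$ with $d|\mathcal C|$ components, whose exterior we call $X$. On each torus of $\partial X$ let $\mu$ be the meridian and let $\lambda$ be the slope determined by the gluing surface. Orient them so that $\lambda\cdot\mu=+1$ in the boundary orientation. Define $M(t)$ to be the Dehn filling of $X$ along $\mu+t\lambda$ on every torus, and let $L(t)$ be the link of cores.

Equivalently, $M(t)$ is obtained from the same copies of $W$ by composing each gluing map with the $t$-th power of the product of the Dehn twists about $\mathcal C$.

The dual graph of the assembly of degree one is a bouquet of circles. Its connected $d$-fold covers correspond to the assemblies of degree $d$. For fixed $t$, the associated manifolds $M(t)$ are the induced covers of the one of degree one.

We now triangulate all the manifolds $X$ at once. Choose a vertex on each curve of $\mathcal C$, and triangulate each pair of pants using only these vertices. This triangulates $S_+$. On $S_-$ use the same triangulated pairs of pants, but insert along each curve of $\mathcal C$ an annulus made of two triangles. The pairs of pants and annuli in $\partial W$ are called *panels*, and their boundary edges are called *rim edges*.

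Extend this to a triangulation of $W$, and then subdivide each tetrahedron by coning from an interior point.

Now glue the copies of $W$ along the pairs of pants only. The result is $X$, and each inserted annulus closes up to a torus $T$ of $\partial X$. This torus has one vertex and three edges $e_T,e'_T,e''_T$. The edge $e_T$ is the image of the rim edges. We name the other two so that $e_T,e_T',e_T''$ is the positive cyclic order around both triangles. Up to sign we then have in $H_1(T)$

$$e_T=\lambda,\qquad e'_T=\mu+a_T\lambda,\qquad e''_T=\mu+(a_T+1)\lambda. \tag{1}$$

The integer $a_T$ depends only on the corresponding curve of $\mathcal C$. Because of the coning, no tetrahedron has two opposite edges which both lie in $\partial X$.

We will need the following standard fact (see [LM, Section 6]).

**Lemma 1.2.** *If a knot $K$ in a 3-manifold $N$ is isotopic into a Heegaard surface of genus $g$, then the exterior of $K$ has a Heegaard splitting of genus $g+1$.*

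**Proof.** Push $K$ slightly into one compression body, and join it to the Heegaard surface by a short vertical arc. Transfer a neighborhood of $K$ and this arc to the other compression body. This stabilizes the splitting once and makes $K$ a core of a compression body. A neighborhood of $K$ can then be removed. □

We end the section with some history. Moriah and Rubinstein [MR] and Rieck and Sedgwick [RS] showed that after most Dehn fillings the core is isotopic into every Heegaard surface of bounded genus. For one boundary torus, normal surface theory allows one to dispense with the bound on the genus (see Bachman [Ba] and Jaco and Sedgwick [JS]).

The reason is the finiteness of boundary slopes, which goes back to Hatcher [Ha]. With several tori this finiteness fails. What remains is a finite union of isotropic subspaces, and their number grows with the manifold. We use Hatcher's isotropy in one block at a time, and we use the common sign of the twists to add up the results.

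## §2. An inequality for edge weights

A *weight* on a triangulated manifold is a real valued function $x$ on its edges. For a tetrahedron, let $x_1,x_2,x_3$ be the sums of $x$ over the three pairs of opposite edges.

**Definition 2.1.** A weight is *admissible* if it is non-negative, satisfies the triangle inequalities on every face, and in every tetrahedron two of the numbers $x_1,x_2,x_3$ are equal. A *type* is a choice of one of the three equations $x_i=x_j$ in each tetrahedron.

The admissible weights of a given type form a polyhedral cone, and there are finitely many types.

For an oriented triangle with sides $a,b,c$ in positive order, put

$$\omega(x,y)=x(a)y(b)-x(b)y(a)+x(b)y(c)-x(c)y(b)+x(c)y(a)-x(a)y(c).$$

For an oriented triangulated surface $R$, let $\omega_R$ be the sum of these forms over the triangles of $R$. Up to a factor this is Thurston's intersection form. The next lemma is the normal surface version of the isotropy in [Ha]; compare [NZ] and [JS].

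**Lemma 2.2.** *If $x$ and $y$ are admissible weights on $W$ of the same type, then $\omega_{\partial W}(x,y)=0$.*

**Proof.** The contributions of interior faces cancel, so it suffices to treat the boundary of one tetrahedron.

Every face contains one edge from each opposite pair, and the three pairs occur in the same cyclic order on all four faces. Any two edges from different pairs lie on exactly one common face. Hence the sum over the four faces is, up to sign, the determinant with rows

$$(1,1,1),\qquad (x_1,x_2,x_3),\qquad (y_1,y_2,y_3).$$

Two of its columns are equal. □

For a panel $R$, let $H_R$ be the linear span of those weights on $R$ which satisfy the triangle inequalities and vanish on $\partial R$.

**Lemma 2.3.** *The form $\omega_R$ vanishes on $H_R$.*

**Proof.** The weights just described form a rational cone. So $H_R$ is spanned by the weights of closed normal curves in the interior of $R$.

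Since $R$ has no interior vertex, such a curve is essential and is determined by its isotopy class. As $R$ is an annulus or a pair of pants, the curve is parallel to a rim edge $e$. Call its weight $h_e$.

Suppose a normal arc cuts off the corner between the sides $a$ and $b$ of a triangle with sides $a,b,c$ in positive order. Its contribution to $\omega(x,\cdot)$ is $x(a)-x(b)$. Thus the three corners of a triangle contribute $0$ in total. So do all the corners at the vertex of $e$, since their sum telescopes to $x(e)-x(e)$.

Let $e,a,b$ be the sides, in positive order, of the triangle of $R$ containing $e$. The curve parallel to $e$ is obtained from the family of all corners at the vertex of $e$ by replacing the two corners adjacent to $e$ with the third corner of this triangle. Therefore

$$\omega_R(x,h_e)=2\,\big(x(a)-x(b)\big). \tag{2}$$

If $x$ satisfies the triangle inequalities and $x(e)=0$, this is zero. □

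For each panel choose a linear projection $\Pi_R$ from the space of weights on $R$ onto $H_R$. We use the same projection for the two copies of a pair of pants in $S_-$ and $S_+$.

If $R$ is an annulus with spanning edges $e',e''$, then $H_R$ is spanned by the weight $h$ which is $1$ on $e'$ and $e''$. In this case we take $\Pi_Rx=x(e')\,h$.

For a weight $x$ on $W$ define

$$\Phi(x)=\sum_R\omega_R(x,\Pi_Rx),\qquad \rho(x)=\sum_{e\ \text{rim edge}}x(e).$$

The first sum runs over all panels, oriented as parts of $\partial W$.

**Lemma 2.4.** *There is a constant $C_0$ such that $|\Phi(x)|\le C_0\,\rho(x)^2$ for every admissible weight $x$ on $W$.*

**Proof.** It suffices to consider one type. Choose finitely many generators for its cone. Write $x=u+y$, where $u$ is a non-negative combination of the generators with $\rho>0$, and $y$ is a non-negative combination of those with $\rho=0$. Then

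$$\|u\|\le C_1\,\rho(u)=C_1\,\rho(x),$$

where $C_1$ depends only on the generators.

On each panel $y$ lies in $H_R$. Hence $\Pi_Ry=y$, and $\omega_R(y,\Pi_Rx)=0$ by Lemma 2.3. It follows that

$$\Phi(x)=\sum_R\omega_R(u,\Pi_Ru+y)=\Phi(u)+\omega_{\partial W}(u,y).$$

The last term vanishes by Lemma 2.2. Since $\Phi$ is a fixed quadratic form, $|\Phi(u)|\le C_2\|u\|^2$, and the lemma follows. □

**Proposition 2.5.** *There is a constant $C$, depending only on the triangulated block, such that for every assembly and every admissible weight $x$ on $X$,*

$$\Big|\sum_T x(e'_T)\big(x(e'_T)-x(e''_T)\big)\Big|\ \le\ C\sum_T x(e_T)^2 .$$

*Both sums run over the tori of $\partial X$.*

**Proof.** Pull $x$ back to each copy of $W$, and add the values of $\Phi$.

Each pair of pants occurs twice, with the same weight, the same projection and opposite orientations. These terms cancel. By (2), the annulus which forms $T$ contributes $2x(e'_T)(x(e'_T)-x(e''_T))$.

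A copy of $W$ has $3|\mathcal C|$ rim edges, and each $e_T$ is the image of three rim edges. By the Cauchy–Schwarz inequality, the sum of $\rho^2$ over all copies is at most $9|\mathcal C|\sum_Tx(e_T)^2$. Now apply Lemma 2.4. □

**Corollary 2.6.** *There is a $t_0$, depending only on the triangulated block, such that for $|t|\ge t_0$ the following holds in every assembly. Let $x$ be an admissible weight on $X$. Suppose that on each torus $T$ it equals $j_T\ge0$ times the weight of the normal curve of slope $\mu+t\lambda$. Then all $j_T$ are zero.*

**Proof.** Let $A=\max|a_T|$ and $t_0=A+C+2$. By (1), the weights of $e_T,e_T',e_T''$ are

$$j_T,\qquad j_T|t-a_T|,\qquad j_T|t-a_T-1|.$$

So $x(e'_T)-x(e''_T)=\operatorname{sign}(t)\,j_T$, with the same sign for every $T$. Proposition 2.5 now gives

$$(|t|-A)\sum_T j_T^2\le C\sum_T j_T^2,$$

and hence $\sum_T j_T^2=0$. □

## §3. Thin position

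In this section we produce admissible weights from Heegaard surfaces. The method is that of Gabai [Ga, Section 4] and Thompson [Th]; a version for knot exteriors is in [Ba]. We need only the edge weights of a level surface, and not its isotopy class. For this reason no irreducibility assumption is required.

**Proposition 3.1.** *Let $\Sigma$ be a Heegaard surface of a 3-manifold $N$. Let $K$ be a non-empty link in $N$, no component of which is isotopic into $\Sigma$. Suppose that the exterior of $K$ is triangulated so that*

*(i) each torus around $K$ has one vertex, and none of its edges is a meridian;*

*(ii) no tetrahedron has two opposite edges in the boundary.*

*Then there is an admissible weight which vanishes on $\partial N$, and which on each torus $T$ around $K$ equals $j_T\ge0$ times the weight of the normal meridian. Moreover some $j_T$ is positive.*

Write the complement of the spines of the two compression bodies as $\Sigma\times(0,1)$, with levels $\Sigma_u$. The spines include $\partial N$.

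Let $\Gamma$ be the union of the interior edges of the triangulation. Shrinking the tubes around $K$ turns $K\cup\Gamma$ into a graph with one vertex on each component of $K$. We move this graph by ambient isotopies, which carry the triangulation along. The tubes are chosen afterwards, as thin as needed.

Let $\Lambda$ be $K$ or $\Gamma$, in Morse position over an interval $I$ of heights. A *peak* is a maximal interval of regular values in $I$ on which $|\Lambda\cap\Sigma_u|$ attains its maximum over $I$. The *girth* of $\Lambda$ over $I$ is the pair (this maximum, the number of peaks), ordered lexicographically.

Let $\alpha$ be a segment of $K$, or of an open edge of $\Gamma$, with ends on $\Sigma_u$. We call $\alpha$ *parallel into* $\Sigma_u$ if it cobounds an embedded disk with an arc of $\Sigma_u$. The disk must otherwise miss $K$, and also $\Gamma$ when $\alpha\subset\Gamma$. Its interior is allowed to meet $\Sigma_u$.

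**Lemma 3.2.** *Let $u$ lie in a peak of $\Lambda$. The girth of $\Lambda$ can be lowered in each of the following cases, and if $\Lambda=\Gamma$ this can be done without moving $K$ or any vertex.*

*(a) Some segment parallel into $\Sigma_u$ crosses $\Sigma_u$ in its interior.*

*(b) Two segments are parallel into $\Sigma_u$, one lying above $\Sigma_u$ and one below, and their disks meet in at most one common endpoint.*

**Proof.** Isotope each segment across its disk into $\Sigma_u$.

In case (a), and in case (b) with a common endpoint, perturb the resulting arc so that it has at most one critical point. In case (b) with disjoint disks, push the upper arc slightly below $\Sigma_u$ and the lower arc slightly above it.

The number of intersections drops throughout the peak containing $u$, and it increases at no level. On every other peak it changes by a constant. So the girth drops. □

**Proof of Proposition 3.1.** Consider all positions of $K\cup\Gamma$, together with an interval $(a,b)$, such that:

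- $K$ has the least possible girth over $(0,1)$, and $(a,b)$ is one of its peaks;
- no vertex has height in $(a,b)$;
- at a vertex of height $a$ the edges of $\Gamma$ leave downward, and at a vertex of height $b$ they leave upward.

Among these choose one for which the girth of $\Gamma$ over $(a,b)$ is least. Let $(c,d)\subset(a,b)$ be a peak of $\Gamma$. At height $c$ there is a minimum of $K$ or of $\Gamma$, and at height $d$ there is a maximum.

Take the tubes so thin that they meet $\Sigma_u$ in meridian disks for all $u$ in an interval $[u_0,u_1]\subset(c,d)$, whose ends are very close to $c$ and $d$. We may assume that the boundaries of these disks are normal curves, and that the edges of the tori are transverse to the meridians.

Suppose that an interior face meets $\Sigma_u$ in an arc with both ends on the same side of the face. An outermost such arc cuts off a disk, whose segment on that side has interior disjoint from $\Sigma_u$. We call the disk *high* or *low* according as this segment lies above or below $\Sigma_u$.

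If the segment lies in $\Gamma$, it is parallel into $\Sigma_u$. If it lies on a tube, we extend the disk radially to $K$, and we obtain a segment of $K$ which is parallel into $\Sigma_u$. The extended disk still has interior disjoint from $\Gamma$.

By rotating a face about the edge on which the minimum at height $c$ lies, we arrange that $\Sigma_{u_0}$ has a low disk. If this minimum belongs to $K$, we use an edge of the torus which runs past the minimum, away from the vertex; there is one by (i). Similarly we arrange that $\Sigma_{u_1}$ has a high disk. Finally, we put the faces in general position with respect to the levels.

*Claim 1. No level $\Sigma_u$ with $u\in[u_0,u_1]$ has both a high and a low disk.*

Two such disks meet at most in endpoints of their segments.

If both segments lie in $\Gamma$, they share at most one endpoint, and Lemma 3.2(b) contradicts the choice of position.

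If both lie in $K$ and they share at most one endpoint, we get the same contradiction for $K$. If they share both endpoints, they form a component of $K$, and the two disks give an isotopy of it into $\Sigma_u$. This was excluded.

In the remaining case we may assume, by symmetry, that the low segment $\alpha_-$ lies in $K$ and the high segment $\alpha_+$ lies in $\Gamma$.

If $\alpha_-$ contains a vertex, first slide the vertex along $\alpha_-$ to a height $a'$ just below $u$, near one end of $\alpha_-$. The edges of $\Gamma$ trail behind it and leave it downward. This changes nothing above height $a'$. If there is no vertex on $\alpha_-$, choose any $a'$ just below $u$.

Next isotope $\alpha_-$ across its disk to an arc with a single minimum, at height $a'$. If there is a vertex, we make it this minimum. Then isotope $\alpha_+$ across its disk to lie just below height $a'$.

The girth of $K$ has not increased, and $(a',b)$ is a peak of $K$. So the new position satisfies the three conditions above. Over $(a',b)$ the number of intersections with $\Gamma$ has nowhere increased. It has dropped throughout $(a',d)$, and it has changed by a constant on every other peak. So the girth of $\Gamma$ over $(a',b)$ is less than its former girth over $(a,b)$. This contradiction proves Claim 1.

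*Claim 2. Some level $\Sigma_u$ with $u\in[u_0,u_1]$, transverse to the faces, has neither a high nor a low disk.*

Suppose not. By Claim 1 there is then a level $\Sigma_u$, tangent to a face, such that the levels just below it have only low disks and those just above it have only high disks.

The existence of such disks depends only on how the arcs in the faces pair up their endpoints. So the tangency is a saddle between two arcs. It destroys an arc joining consecutive points $p_1,p_2$ of a side, and it creates an arc joining consecutive points $p_2,p_3$ of the same side.

At the critical level, the intersection with the face contains an arc from $p_1$ through the saddle to $p_3$. This arc cobounds a disk with the segment $[p_1,p_3]$, and the segment crosses $\Sigma_u$ at $p_2$.

If the segment lies in $\Gamma$, Lemma 3.2(a) gives a contradiction. If it lies on a tube, there are two cases. When the corresponding component of $K$ meets $\Sigma_u$ more than twice, Lemma 3.2(a) lowers the girth of $K$. When it meets $\Sigma_u$ exactly twice, the segment runs once around the tube, and the disk gives an isotopy of that component into $\Sigma_u$. Both are impossible, which proves Claim 2.

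Fix a level $\Sigma_u$ as in Claim 2, and put $x(e)=|e\cap\Sigma_u|$. All arcs of $\Sigma_u$ in the faces are normal, so $x$ satisfies the triangle inequalities. Apart from closed curves inside faces, $\Sigma_u$ meets the boundary of each tetrahedron $\Delta$ in disjoint normal curves.

*Claim 3. These curves have length $3$, $4$ or $8$.*

Any other normal curve on $\partial\Delta$ meets each of two opposite edges at least three times. By (ii), one of these edges belongs to $\Gamma$. Let $p$ and $q$ be the outermost points of the curve on this edge.

Push an arc of the curve from $p$ to $q$ slightly into $\Delta$, within $\Sigma_u$. The result is an unknotted arc in the ball $\Delta$. So it cobounds a disk with the segment $[p,q]$, and the interior of this disk lies in the interior of $\Delta$. Since $[p,q]$ crosses $\Sigma_u$ in its interior, Lemma 3.2(a) gives a contradiction. This proves Claim 3.

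Curves of length $3$, $4$ and $8$ contribute $(1,1,1)$, $(0,2,2)$ and $(4,2,2)$ to $(x_1,x_2,x_3)$, up to order. Disjoint normal curves of length greater than $3$ on $\partial\Delta$ are parallel. So two of the three sums are equal, and $x$ is admissible.

The level $\Sigma_u$ misses $\partial N$. It meets the tori around $K$ in normal meridians, and there is at least one of these because $u\in(a,b)$. □

## §4. Heegaard surfaces of twisted assemblies

We now combine the last two sections. Let $t_0$ be as in Corollary 2.6.

**Proposition 4.1.** *Let $|t|\ge t_0$ and consider any assembly. Let $L'$ be a proper sublink of $L(t)$, possibly empty, and let $N$ be its exterior in $M(t)$. Then for every Heegaard surface $\Sigma$ of $N$, some component of $L(t)-L'$ is isotopic in $N$ into $\Sigma$.*

**Proof.** Put $K=L(t)-L'$. The exterior of $K$ in $N$ is $X$, and the meridians of $K$ have slope $\mu+t\lambda$. By (1), and since $|t|\ge A+2$, this is not the slope of an edge. So the triangulation of Section 1 satisfies conditions (i) and (ii) of Proposition 3.1.

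If no component of $K$ were isotopic into $\Sigma$, that proposition would give a weight on $X$ which is excluded by Corollary 2.6. □

**Proof of Theorem 0.3.** Part (a) is Proposition 4.1 with $L'$ empty.

For part (b), apply Proposition 4.1 to a minimal genus Heegaard surface of $N$. By Lemma 1.2, some further component can be added to $L'$ so that the Heegaard genus of the exterior rises by at most one. Starting with the empty link and repeating this $|L|$ times, we obtain $g(X)\le g(M(t))+|L|$.

The other inequality holds because a Heegaard surface of $X$ remains a Heegaard surface after Dehn filling. □

## §5. The examples

We use three published results. The *distance* between two sets of curves on a surface is measured in the curve complex.

**Theorem 5.1** (Li [Li2]). *There is an irreducible 3-manifold $Z_0$, containing no incompressible torus and with connected boundary of genus at least two, such that $r(Z_0)<g(Z_0)$.*

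This is the manifold with boundary from which the closed examples of [Li2] are made.

**Theorem 5.2** (Li [Li1]). *Let $Z$ be an irreducible 3-manifold with connected compressible boundary $F$ of genus at least two. Glue a handlebody $H$ to $Z$ along $F$. There is a number $D$, depending only on $Z$, with the following property. If the curves bounding disks in $Z$ are at distance at least $D$ from those bounding disks in $H$, then $g(Z\cup H)=g(Z)$.*

**Theorem 5.3** (Scharlemann [Sc], extending work of Hempel and Hartshorn). *A 3-manifold with a Heegaard splitting of distance at least three contains no essential sphere, disk, annulus or torus.*

We also use the additivity of Heegaard genus under connected sum and boundary connected sum (Haken; Casson and Gordon [CG]).

Fix $k,m\ge1$, and put $r_0=r(Z_0)$ and $s=\max(4m,2k)$. Let $Z$ be the boundary connected sum of $s$ copies of $Z_0$. It is irreducible and contains no incompressible torus. Its boundary $F$ is compressible and has genus at least $4m$. Moreover

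$$r(Z)\le sr_0,\qquad g(Z)\ge s(r_0+1).$$

The curves bounding disks in $Z$ all bound disks in some handlebody with boundary $F$. So by [He] we can glue a handlebody $H$ to $Z$ at distance at least $\max(D,3)$. Put $\widehat W=Z\cup H$. Theorem 5.2 gives

$$g(\widehat W)\ge s(r_0+1). \tag{3}$$

Write $H$ as a boundary connected sum of $2m$ handlebodies of genus two and one further handlebody. From each of the first $2m$ summands remove the interior of a smaller concentric copy $J_i$. What remains of $H$ is a compression body $V$ with $\partial_+V=F$.

Put $W=Z\cup V$. Since $\pi_1F\to\pi_1V$ is onto, we have

$$r(W)\le r(Z)\le sr_0. \tag{4}$$

On each $\partial J_i$ choose three meridians of $J_i$ which cut it into two pairs of pants. Identify $\partial J_{2i-1}$ with $\partial J_{2i}$ by an orientation reversing homeomorphism which matches these meridians. This makes $W$ a block. The surface $S$ has $m$ components, and $|\mathcal C|=3m$.

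Fix $t\ge t_0$, and let $M$ be the manifold $M(t)$ of the assembly of degree one. The map from $M$ to the dual graph induces an epimorphism $\theta:\pi_1M\to F_m$.

**Lemma 5.4.** *The manifold $M$ is hyperbolic.*

**Proof.** Let $V'\subset Z$ be the compression body obtained by compressing $F$ maximally into $Z$. Let $Z'$ be the closure of $Z-V'$. Each component of $Z'$ is irreducible, has incompressible boundary, and contains no incompressible torus.

The surface $F$ is a Heegaard surface of $Y=V'\cup V$. Its distance is at least three, because every disk of $V$ is a disk of $H$. So Theorem 5.3 applies to $Y$.

The manifold $M$ is obtained from $Y$ and $Z'$ by gluing along incompressible surfaces of genus at least two. Each of these surfaces has $Y$ on at least one side. Hence $M$ is irreducible and Haken.

An incompressible torus in $M$ could be isotoped either to lie in $Y$ or $Z'$, or to meet $Y$ in essential annuli. None of these is possible.

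Nor is $M$ Seifert fibered. If it were, the gluing surfaces would be horizontal and $Y$ would be an $I$-bundle, which contains essential annuli. So $M$ is hyperbolic by Thurston's theorem for Haken manifolds. □

Now let $\widetilde M$ be the cover of $M$ which corresponds to a subgroup of index $d$ in $F_m$. It is the manifold $M(t)$ of an assembly of degree $d$. As before, $X$ denotes the exterior of the link of this assembly.

**Lemma 5.5.** *We have $r(\widetilde M)\le d(sr_0+m-1)+1$.*

**Proof.** The dual graph has $d$ vertices and $md$ edges. So $\pi_1\widetilde M$ is generated by $d$ copies of $\pi_1W$ together with $md-d+1$ further elements. Now use (4). □

**Lemma 5.6.** *We have $g(\widetilde M)\ge d(sr_0+s-m-1)+1$.*

**Proof.** Fill every torus of $\partial X$ along the slope $\lambda$. The $2md$ pairs of pants in $X$ are then capped off to spheres.

Cutting along these spheres divides each filling torus into two 2-handles. They are attached to the copies of $W$ along the chosen meridians of the handlebodies $J_i$. So each of the $d$ pieces is $\widehat W$ with some balls removed.

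The filled manifold is therefore the connected sum of $d$ copies of $\widehat W$ and $2md-d+1$ copies of $S^1\times S^2$. Dehn filling does not raise Heegaard genus, so (3) gives

$$g(X)\ge ds(r_0+1)+2md-d+1.$$

The link has $3md$ components. By Theorem 0.3(b), $g(\widetilde M)\ge g(X)-3md$, and the lemma follows. □

**Proof of Theorem 0.2.** The manifold $M$ is closed and hyperbolic by Lemma 5.4. Since $s\ge4m$, Lemmas 5.5 and 5.6 give

$$g(\widetilde M)-r(\widetilde M)\ \ge\ d(s-2m)\ \ge\ ds/2 .$$

This is at least $kd$, because $s\ge2k$. Lemma 5.5 also gives $r(\widetilde M)\le ds(r_0+1)$. So the second inequality of the theorem holds with $\varepsilon=1/(2r_0+2)$, which depends on neither $k$ nor $m$. □

**Proof of Theorem 0.1.** Apply Theorem 0.2 with $m=1$. Divide the inequality $g(M_n)\ge r(M_n)+kn$ by $n$, and pass to the lower limit. □

**Remark 5.7.** Only the properties of $Z_0$ stated in Theorem 5.1 were used. Letting $s$ grow, one obtains closed hyperbolic pairs for which $hg/rg$ exceeds any prescribed number below $g(Z_0)/r(Z_0)$. So any improvement of Li's ratio for such manifolds with boundary carries over to gradients.

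## §6. References

[AN] M. Abért, N. Nikolov; *Rank gradient, cost of groups and the rank versus Heegaard genus problem*, J. Eur. Math. Soc. 14 (2012) 1657–1677.

[Ba] D. Bachman; *Heegaard splittings with boundary and almost normal surfaces*, Topology Appl. 116 (2001) 153–184.

[BZ] M. Boileau, H. Zieschang; *Heegaard genus of closed orientable Seifert 3-manifolds*, Invent. Math. 76 (1984) 455–468.

[CG] A. Casson, C. McA. Gordon; *Reducing Heegaard splittings*, Topology Appl. 27 (1987) 275–283.

[DFV] J. DeBlois, S. Friedl, S. Vidussi; *Rank gradients of infinite cyclic covers of 3-manifolds*, Michigan Math. J. 63 (2014) 65–81.

[Ga] D. Gabai; *Foliations and the topology of 3-manifolds III*, J. Differential Geom. 26 (1987) 479–536.

[Ha] A. Hatcher; *On the boundary curves of incompressible surfaces*, Pacific J. Math. 99 (1982) 373–377.

[He] J. Hempel; *3-manifolds as viewed from the curve complex*, Topology 40 (2001) 631–657.

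[JS] W. Jaco, E. Sedgwick; *Decision problems in the space of Dehn fillings*, Topology 42 (2003) 845–906.

[La] M. Lackenby; *Heegaard splittings, the virtually Haken conjecture and Property (τ)*, Invent. Math. 164 (2006) 317–359.

[Li1] T. Li; *Heegaard surfaces and the distance of amalgamation*, Geom. Topol. 14 (2010) 1871–1919.

[Li2] T. Li; *Rank and genus of 3-manifolds*, J. Amer. Math. Soc. 26 (2013) 777–829.

[LM] M. Lustig, Y. Moriah; *3-manifolds with irreducible Heegaard splittings of high genus*, Topology 39 (2000) 589–618.

[MR] Y. Moriah, H. Rubinstein; *Heegaard structures of negatively curved 3-manifolds*, Comm. Anal. Geom. 5 (1997) 375–412.

[NZ] W. Neumann, D. Zagier; *Volumes of hyperbolic three-manifolds*, Topology 24 (1985) 307–332.

[RS] Y. Rieck, E. Sedgwick; *Persistence of Heegaard structures under Dehn filling*, Topology Appl. 109 (2001) 41–53.

[Sc] M. Scharlemann; *Proximity in the curve complex: boundary reduction and bicompressible surfaces*, Pacific J. Math. 228 (2006) 325–348.

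[Th] A. Thompson; *Thin position and the recognition problem for $S^3$*, Math. Res. Lett. 1 (1994) 613–630.

[Z] M. Zevenbergen; *Arithmetic hyperbolic manifolds with bounded rank*, arXiv:2610.18841.
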